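\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Coro}{Corollary}
\newtheorem{Lemm}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Theo}{Theorem}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\centerline{\bf\Large A Riemann--Roch Formula for the}
\smallskip
\centerline{\bf\Large Bergman and Szeg\"o Projectors}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The trace of the Szeg\"o or Bergman projector of a strictly pseudoconvex domain diverges. Its logarithmic coefficient, introduced by Hirachi and studied by Boutet de Monvel, turned out to be zero. We compute the constant term, which involves the kernel in the whole domain and not only its singularity. For every strictly pseudoconvex domain in a Stein manifold it is given by a Riemann--Roch formula. In particular the Bergman kernel of an $n$-dimensional domain differs from the $n$-th Tian--Yau--Zelditch coefficient of a complete K\"ahler metric by an integrable form of total mass zero. In $\mathbb C^2$ the integral of the Bergman kernel minus the normalized K\"ahler--Einstein volume form is $(\chi+\mu)/12$, where $\chi$ is the Euler characteristic and $\mu$ the Burns--Epstein invariant. This number is also the total regular part of the Szeg\"o kernel on the boundary. It is positive unless the domain is covered by the ball.
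\end{abstract}

%%%%%%%%%%%  1  %%%%%%%%%%%%%
\section{Introduction}

Let $\Omega$ be a relatively compact domain in a Stein manifold of dimension $n\ge2$, with smooth strictly pseudoconvex boundary $X$. Fix a smooth defining function $\rho$, positive in $\Omega$, such that
$$
\omega=-\frac i{2\pi}\,\partial\bar\partial\log\rho
$$
is a K\"ahler form on $\Omega$. Any defining function has this property near $X$, and acquires it everywhere after a modification on a compact subset.

For a holomorphic $n$-form $v$ put $|v|^2=2^{-n}i^{n^2}v\wedge\bar v$. Thus $|dz_1\cdots dz_n|^2$ is the Lebesgue volume $dV$. For $\alpha>-1$, let $H_\alpha$ be the Hilbert space of holomorphic $n$-forms with $\int_\Omega\rho^\alpha|v|^2<\infty$. Its Bergman density is the $2n$-form
$$
B_\alpha=\rho^\alpha\sum_k|v_k|^2,\qquad (v_k)\mbox{ an orthonormal basis of }H_\alpha .
$$
The form $B_0$ does not depend on $\rho$. In $\mathbb C^n$ it is $K(z,z)\,dV$, with $K$ the Bergman kernel. We define the Szeg\"o density $S=\sum|v_k|^2$ in the same way from the norm $\int_X|v|^2/d\rho$. Every smooth surface element arises from some $\rho$.

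For the unit ball, with $\rho=1-|z|^2$, one has $B_\alpha=\binom{\alpha+n}n\omega^n$. In general the integral of $B_\alpha$, which should be the dimension of $H_\alpha$, diverges. So does the trace of the Szeg\"o projector:
\begin{equation}\label{sigma}
\int_{\rho=\epsilon}S/d\rho\;=\;\sum_{k=1}^n\sigma_k\epsilon^{-k}+L\log\epsilon+\sigma_0+o(1)\qquad(\epsilon\to0).
\end{equation}

Fefferman \cite{F3} proposed to treat these kernels as analogues of the heat kernel, whose integrated coefficients give index theorems. With this in mind Hirachi \cite{Hi} introduced the logarithmic trace $L$ and proved that it is a deformation invariant of the CR structure. Boutet de Monvel showed that it is a contact invariant, defined for all Toeplitz projectors \cite{B1}, and then that it is always zero \cite{B2}; see also \cite{Po}. So $L$ carries no index theorem.

We show that the constant term does. The coefficients $\sigma_1,\dots,\sigma_n$ and $L$ can be read from the singularity of the kernel. The constant term cannot: adding a projector of rank one increases it by $1$.

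\medskip
Recall the Tian--Yau--Zelditch expansion. At each point of $\Omega$,
\begin{equation}\label{TYZ}
B_\alpha\sim\sum_{j\ge0}\alpha^{n-j}a_j\qquad(\alpha\to\infty,\ \alpha\in\mathbb N).
\end{equation}
The $2n$-forms $a_j=a_j(\omega)$ are $\omega^n$ times universal polynomials in the curvature of $\omega$ and its covariant derivatives \cite{E1,BBS,Lu}. For instance
$$
a_0=\frac{\omega^n}{n!},\qquad a_1=-\frac12\,c_1\wedge\frac{\omega^{n-1}}{(n-1)!},
$$
where $c_k$ is the $k$-th Chern form. On a compact manifold, if $\omega$ is the curvature of a line bundle $\mathcal L$, then $\sum_{j\le n}\alpha^{n-j}\int a_j$ is the Riemann--Roch polynomial of $\mathcal L^\alpha$ twisted by the canonical bundle. In fact $a_j$ is the corresponding Todd integrand plus a natural divergence \cite{AH}.

\begin{Theo}\label{th1}
For every integer $\alpha\ge0$ the form $B_\alpha-\sum_{j\le n}\alpha^{n-j}a_j$ is integrable on $\Omega$. For every holomorphic function $f$ that is smooth up to the boundary,
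$$
\int_\Omega f\,\Big(B_\alpha-\sum_{j=0}^n\alpha^{n-j}a_j\Big)=0 .
$$
In particular $\int_\Omega(B_0-a_n)=0$.
\end{Theo}

Thus the truncated expansion \eqref{TYZ} is exact after integration, down to $\alpha=0$, and no boundary correction is needed.

Write $\fp\int$ for the constant term in the expansion of $\int_{\rho>\epsilon}$, and put
$$
P(\alpha)=\sum_{j=0}^n\alpha^{n-j}\,\fp\int_\Omega a_j .
$$
This polynomial plays the role of a Hilbert polynomial. If $\Omega\subset\mathbb C^n$ and $\rho$ is Fefferman's approximate solution of the Monge--Amp\`ere equation, its leading coefficient is a multiple of the total $Q'$-curvature \cite{HMM}. The Szeg\"o projector corresponds to $\alpha=-1$.

\begin{Theo}\label{th2}
In \eqref{sigma} we have $L=0$ and $\sigma_0=P(-1)$. For every real $\alpha>-1$, the meromorphic continuation of $s\mapsto\int_\Omega\rho^sB_\alpha$ is regular at $s=0$, with value $P(\alpha)$.
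\end{Theo}

In $\mathbb C^2$ these formulas become explicit. Let $u$ be the Cheng--Yau solution of the Monge--Amp\`ere equation \cite{CY}, so that $-i\partial\bar\partial\log u$ is the complete K\"ahler--Einstein metric. Let $W^-$ be its anti-self-dual Weyl tensor. Let $\mu(X)$ be the Burns--Epstein invariant \cite{BE1}, normalized by $\mu(S^3)=-1$.

\begin{Theo}\label{th3}
For every smoothly bounded strictly pseudoconvex domain $\Omega\subset\mathbb C^2$,
\begin{equation}\label{dim2}
\int_\Omega\Big(K(z,z)-\frac2{\pi^2u^3}\Big)dV\;=\;\frac1{96\pi^2}\int_\Omega|W^-|^2\,d{\rm vol}\;=\;\frac{\chi(\Omega)+\mu(X)}{12}.
\end{equation}
If $\rho$ is Fefferman's function and $S=S(z,z)\,dV$, the same number equals
$$
\int_X\Big(S(z,z)-\frac1{\pi^2\rho^2}\Big)\Big|_X\;dV/d\rho .
$$
It is nonnegative, and it vanishes exactly when $\Omega$ is covered by the ball.
\end{Theo}

\medskip
The proof of Theorems \ref{th1} and \ref{th2} lets the weight vary. All the spaces $H_\alpha$ are completions of one space of boundary values. The change of the constant term with $\alpha$ is therefore a Toeplitz residue, and we show that this residue is a \emph{polynomial} in $\alpha$. A polynomial is determined by its behaviour at infinity, where \eqref{TYZ} applies.

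Several ingredients are borrowed. The passage from a Hartogs domain to \eqref{TYZ} is the method of Engli\v s \cite{E1}, and the integrability statement in Theorem \ref{th1} is a refinement of his argument. The description of weighted norms by Toeplitz operators goes back to \cite{B0}, and their holomorphic dependence on $\alpha$ to \cite{E2}. The residue is Guillemin's \cite{Gu}. The second equality in \eqref{dim2} is due to Burns and Epstein \cite{BE2}, and the equality $L=0$, which we obtain again, to Boutet de Monvel \cite{B2}.

The closest earlier index theorems are that of Donnelly and Fefferman for the Bergman metric \cite{DF} and the formulas for the relative index of two Szeg\"o projectors \cite{LNT,Ep,BLTW}. Renormalized characteristic numbers are studied in \cite{BE2,HMM,Ma}. To our knowledge the constant term of the trace of a single projector has not been computed before.

We do not treat contact manifolds without a Stein filling. Nor do our results address the pointwise vanishing of the logarithmic term, which is Ramadanov's problem.

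%%%%%%%%%%%  2  %%%%%%%%%%%%%
\section{Weighted Bergman projectors}

We need two facts about $B_\alpha$. The first makes \eqref{TYZ} uniform up to the boundary. Sizes of $2n$-forms are measured against a fixed smooth volume form on $\bar\Omega$.

\begin{Prop}\label{unif}
For $j\le n$ the form $\rho^{n+1}a_j$ is smooth on $\bar\Omega$. The forms
$$
E_\alpha=B_\alpha-\sum_{j\le n}\alpha^{n-j}a_j\qquad(\alpha\in\mathbb N)
$$
satisfy $|E_\alpha|\le C_\alpha(1+|\log\rho|)$, and $\sup_\Omega|E_\alpha|=O(1/\alpha)$ as $\alpha\to\infty$.
\end{Prop}

\noindent Proof: put $r=\rho(z)-|w|^2$ and $\hat\Omega=\{r>0\}\subset\Omega\times\mathbb C$. This domain is strictly pseudoconvex: at points with $w\ne0$ because $\omega>0$, and at points with $w=0$ because $\Omega$ is.

Consider the Hardy space of series $\sum v_\alpha(z)w^\alpha$, whose coefficients are holomorphic $n$-forms, with the norm
$$
\int_\Omega\frac1{2\pi}\int_0^{2\pi}\Big|\sum v_\alpha\rho^{\alpha/2}e^{i\alpha\theta}\Big|^2d\theta=\sum_\alpha\int_\Omega\rho^\alpha|v_\alpha|^2 .
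$$
The measure used here is a smooth volume element divided by $dr$, so it is smooth and positive on all of $\partial\hat\Omega$. The Szeg\"o kernel of this space satisfies
\begin{equation}\label{FR}
\hat S\big((z,w),(z,w')\big)=\sum_{\alpha\ge0}\rho(z)^{-\alpha}B_\alpha(z)\,(w\bar w')^\alpha .
\end{equation}

Put
$$
\chi_j(r)=(n-j)!\,r^{j-n-1}\quad(j\le n),\qquad
\chi_j(r)=\frac{(-1)^{j-n}}{(j-n-1)!}\,r^{j-n-1}\log r\quad(j>n).
$$
By the theorem of Boutet de Monvel and Sj\"ostrand \cite{BS}, $\hat S$ is smooth on the closure away from the boundary diagonal. Near that diagonal it has an expansion $\sum\phi_j\chi_j(r)$, in which $r$ and the smooth coefficients $\phi_j$ are extended almost analytically from the diagonal. The remainder has any prescribed finite regularity once enough terms are taken.

By rotation invariance we can take the $\phi_j$ to be smooth functions of $(z,|w|^2)$. Now $|w|^2=\rho-r$, and $r\chi_j$ is a multiple of $\chi_{j+1}$ modulo smooth functions. By Taylor's formula in $r$ we can therefore take $\phi_j=\phi_j(z)$, smooth on $\bar\Omega$. With $t=w\bar w'$ and $J$ large, we get
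$$
\hat S\big((z,w),(z,w')\big)=\sum_{j\le J}\phi_j(z)\chi_j(\rho(z)-t)+R(z,t),
$$
where $R$ and $\partial_w\partial_{\bar w'}R$ are bounded for $|w|^2,|w'|^2<\rho(z)$, uniformly in $z$.

The remainder is holomorphic in $t$, say $R=\sum R_\alpha t^\alpha$. Cauchy's inequalities give $|R_0|\le C$, and $\alpha^2|R_\alpha|\rho^{\alpha-1}\le C$ for $\alpha\ge1$.

If $\alpha\ge j-n$, then $\rho^\alpha$ times the coefficient of $t^\alpha$ in $\chi_j(\rho-t)$ is
$$
\gamma_j(\alpha)\,\rho^{j-n-1},\qquad \gamma_j(\alpha)=\frac{\Gamma(\alpha+n+1-j)}{\Gamma(\alpha+1)} .
$$
If $\alpha<j-n$, the same quantity is $O(1+|\log\rho|)$. For $j\le n$ the function $\gamma_j$ is a polynomial of degree $n-j$, and for $j>n$ it is $O(1/\alpha)$. By \eqref{FR}, the forms
$$
B_\alpha-\sum_{j\le n}\gamma_j(\alpha)\rho^{j-n-1}\phi_j
$$
satisfy the two estimates of the proposition.

Finally fix $z$ and let $\alpha\to\infty$. Comparison with \eqref{TYZ} gives the identity of polynomials
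$$
\sum_{j\le n}\gamma_j(\alpha)\rho^{j-n-1}\phi_j=\sum_{j\le n}\alpha^{n-j}a_j ,
$$
which completes the proof. \hfill$\square$

\medskip
The second fact is the main step. Fix $f$ as in Theorem \ref{th1}. For $\re s$ large, put
$$
Z(\alpha,s)=\frac{\Gamma(\alpha+1)}{\Gamma(\alpha+s+1)}\int_\Omega f\rho^sB_\alpha\quad(\alpha>-1),\qquad
Z(-1,s)=\frac1{\Gamma(s)}\int_\Omega f\rho^{s-1}S .
$$

\begin{Prop}\label{poly}
For real $\alpha\ge-1$ the function $Z(\alpha,s)$ continues meromorphically in $s$. There are a constant $\ell$ and a polynomial $Q$ such that
$$
Z(\alpha,s)=\frac\ell s+Q(\alpha)+O(s)\qquad(s\to0)
$$
for all $\alpha\ge-1$.
\end{Prop}

The proof is given in \S\ref{Toepl}.

%%%%%%%%%%%  3  %%%%%%%%%%%%%
\section{Constant term of the trace}\label{const}

\noindent Proof of Theorem \ref{th1}: integrability follows from Proposition \ref{unif}. Since $\rho^{n+1}a_j$ is smooth, the integral $\int f\rho^sa_j$ is meromorphic in $s$, and
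$$
\int_\Omega f\rho^sa_j=\frac{\ell_j}s+\fp\int_\Omega fa_j+O(s)
$$
for some constants $\ell_j$. Put $P_f(\alpha)=\sum_{j\le n}\alpha^{n-j}\fp\int fa_j$.

For $\alpha\in\mathbb N$ we expand $\int f\rho^sB_\alpha$ at $s=0$ in two ways, using Propositions \ref{unif} and \ref{poly}. The polar terms and the constant terms give
\begin{align}
\sum_{j\le n}\alpha^{n-j}\ell_j&=\ell,\label{res}\\
\int_\Omega fE_\alpha&=Q(\alpha)-P_f(\alpha)+\ell\,\frac{\Gamma'(\alpha+1)}{\Gamma(\alpha+1)} .\label{key}
\end{align}
Let $\alpha\to\infty$. The left side of \eqref{key} tends to zero. The right side is a polynomial plus $\ell\log\alpha+o(1)$. Hence $\ell=0$ and $Q=P_f$. Returning to \eqref{key}, we find $\int fE_\alpha=0$ for every $\alpha\in\mathbb N$. \hfill$\square$

\medskip
We record that \eqref{res} now gives
\begin{equation}\label{nopole}
\ell_0=\dots=\ell_n=0 .
\end{equation}

\noindent Proof of Theorem \ref{th2}: take $f=1$. We have just shown that $Z(\alpha,s)=P(\alpha)+O(s)$ for all real $\alpha\ge-1$. This is the assertion for $\alpha>-1$. By \eqref{sigma},
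$$
\int_\Omega\rho^{s-1}S=-\frac L{s^2}+\frac{\sigma_0}s+O(1).
$$
Since $1/\Gamma(s)=s+O(s^2)$, it follows that $L=0$ and $\sigma_0=P(-1)$. \hfill$\square$

\medskip
The K\"ahler--Einstein metric does not come from a smooth defining function, but the formula extends to it. Let $\Omega\subset\mathbb C^n$, and let $J$ denote Fefferman's Monge--Amp\`ere operator. Let $u$ be the Cheng--Yau solution of $J[u]=1$, and put $\omega_u=-\frac i{2\pi}\partial\bar\partial\log u$.

\begin{Coro}\label{KE}
The form $K(z,z)\,dV-a_n(\omega_u)$ is integrable, and its integral against every $f$ as in Theorem \ref{th1} is zero.
\end{Coro}

\noindent Proof: let $\rho$ be a Fefferman defining function, so that $J[\rho]=1+O(\rho^{n+1})$ \cite{F2}. By the expansion of Lee and Melrose \cite{LM}, the function $g=\log(u/\rho)$ and all its covariant derivatives for $\omega_u$ are $O(\rho^{n+1}|\log\rho|)$ near $X$.

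Take a smooth cutoff $\kappa$ with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. Put
$$
\rho_\delta=\rho\,\exp\big(\kappa(\rho/\delta)\,g\big).
$$
This function equals $\rho$ near $X$ and equals $u$ where $\rho\ge2\delta$. The covariant derivatives of $\kappa(\rho/\delta)$ are bounded uniformly in $\delta$. So for small $\delta$ the form $\omega_\delta$ defined by $\rho_\delta$ is positive.

The difference $a_j(\omega_\delta)-a_j(\omega_u)$ is supported in $\{\rho\le2\delta\}$. There it is at most $C\rho^{n+1}|\log\rho|\,\omega_u^n\le C'|\log\rho|\,dV$. Therefore
\begin{equation}\label{approx}
\int_\Omega|a_j(\omega_\delta)-a_j(\omega_u)|\longrightarrow0\qquad(\delta\to0).
\end{equation}
Apply Theorem \ref{th1} to $\rho_\delta$ with $\alpha=0$, and let $\delta\to0$. \hfill$\square$

%%%%%%%%%%%  4  %%%%%%%%%%%%%
\section{Families of Toeplitz operators}\label{Toepl}

Let $H$ be the Hardy space with norm $\int_X|v|^2/d\rho$, and let $\Pi$ be its Szeg\"o projector. Let $q(x,y)$ be an almost analytic extension of $\rho-C\rho^2$. For $C$ large,
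$$
\re q(x,y)\ge c\,\big(\rho(x)+\rho(y)+|x-y|^2\big)
$$
near the boundary diagonal of $\bar\Omega\times\bar\Omega$. By \cite{BS}, the Szeg\"o kernel is, modulo smooth functions,
\begin{equation}\label{BS}
S(x,y)=\int_1^\infty e^{-\lambda q(x,y)}\,\lambda^{n-1}b^\Pi(x,y,\lambda)\,d\lambda ,
\end{equation}
with $b^\Pi$ a classical symbol of degree $0$. We use the calculus of such integrals \cite{MS,BS,BG}. The only addition is to keep track of the dependence on parameters.

\subsection{Polynomial families}\label{fam}

Let $p$ range over a connected open set in $\mathbb C^2$, and let $m(p)$ be an affine function. All constructions below are made on relatively compact sets of parameters.

We call a family $T(p)$ of operators on $X$ \emph{polynomial of order $m$} if its kernel has the form
\begin{equation}\label{ker}
\int_1^\infty e^{-\lambda q(x,y)}\lambda^{n-1+m(p)}\,b(x,y,\lambda;p)\,d\lambda+R(x,y;p)
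\end{equation}
with the following properties:
\begin{itemize}
\item $b\sim\sum_{j\ge0} b_j\lambda^{-j}$ is a classical symbol supported near the diagonal, $R$ is smooth, and both are holomorphic in $p$;
\item each Taylor coefficient of each $b_j$ along the diagonal is a polynomial in $p$, whose coefficients are smooth on $X$.
\end{itemize}

If all the $b_j$ are flat along the diagonal, the kernel is smooth, because $\re q\ge c|x-y|^2$. So only the Taylor series matter modulo smooth kernels.

These series can be normalized. Choose a vector field $V$ on $X$ transverse to the contact distribution; then $V_xq\ne0$ on the diagonal. By Weierstrass division, a Taylor series along the diagonal is uniquely of the form $b'+qb''$ with $V_xb'=0$. Integration by parts in $\lambda$ replaces $qb''\lambda^k$ by $kb''\lambda^{k-1}$. Here $k$ is affine in $p$, so polynomial dependence is preserved.

We therefore assume from now on that the Taylor series of every $V_xb_j$ vanishes. The Taylor series of the $b_j$ are then determined by the operator. Indeed, if the kernel is smooth, its leading amplitude is formally divisible by $q$ and hence flat, and the other terms follow by induction.

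\begin{Lemm}\label{comp}
The product of two polynomial families, of orders $m$ and $m'$, is polynomial of order $m+m'$.
\end{Lemm}

\noindent Proof: write the second frequency variable as $\lambda\tau$. The phase of the product is $\lambda\Phi$, where
$$
\Phi=q(x,z)+\tau q(z,y),\qquad z\in X .
$$
We apply the method of stationary phase in $(z,\tau)$, as for $\Pi\circ\Pi$. For $x=y$ the critical point is $z=x$, $\tau=1$, and it is nondegenerate. The critical value is $e(x,y)q(x,y)$, with $e=1$ on the diagonal.

Rescale $\lambda$ by $e$. Each Taylor coefficient of the new amplitude is then a finite sum of products, with coefficients independent of $p$. The factors are derivatives of the two amplitudes on the diagonal, and derivatives of powers of $\tau$ and $e$ whose exponents are affine in $p$. The latter are evaluated at $\tau=e=1$, so they too are polynomials in $p$. \hfill$\square$

\subsection{The weighted norms}

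For $\re\alpha>-1$ define an operator $A_\alpha=\Pi A_\alpha\Pi$ by
$$
\langle A_\alpha v,v'\rangle_H=\frac1{\Gamma(\alpha+1)}\int_\Omega\rho^\alpha\,2^{-n}i^{n^2}v\wedge\bar v' ,
$$
for $v,v'$ holomorphic and smooth on $\bar\Omega$. The distribution $t_+^\alpha/\Gamma(\alpha+1)$ is entire in $\alpha$ and equals the Dirac mass at $\alpha=-1$. So $A_\alpha$ is defined for all $\alpha\in\mathbb C$, and $A_{-1}=\Pi$.

\begin{Lemm}\label{A}
The family $A_\alpha$ is polynomial of order $-\alpha-1$. For $\alpha$ in a complex neighbourhood of $[-1,\infty)$ it is invertible on the smooth elements of $H$. The inverse $A_\alpha^{-1}=\Pi A_\alpha^{-1}\Pi$ is polynomial of order $\alpha+1$.
\end{Lemm}

\noindent Proof: the kernel of $A_\alpha$ is
$$
\frac1{\Gamma(\alpha+1)}\int_{z\in\Omega}S(x,z)\,S(z,y)\,\rho(z)^\alpha .
$$
Compact subsets of $\Omega$ contribute smooth kernels. Near $X$ write $z=(z',t)$, with $z'\in X$ and $t=\rho(z)$, and insert \eqref{BS}. The phase is $\lambda(\Phi+th)$, where $\Phi$ is the function in Lemma \ref{comp}, evaluated at $z'$, and $h$ is smooth. At $x=y=z'$, $t=0$ we have $\re h=(1+\tau)/2$. If moreover $\tau=1$, then $h=\partial_t\rho=1$.

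We integrate in $t$ first. Put $h_0=h|_{t=0}$. Expand the amplitudes and $e^{-\lambda t(h-h_0)}$ in powers of $t$, and use
$$
\frac1{\Gamma(\alpha+1)}\int_0^\infty t^{\alpha+k}e^{-\lambda th_0}dt=(\alpha+1)\cdots(\alpha+k)\,(\lambda h_0)^{-\alpha-k-1}.
$$
By Laplace's method the result is $\lambda^{-\alpha-1}$ times a classical symbol, entire in $\alpha$. Each of its homogeneous terms is $h_0^{-\alpha-1}$ times a polynomial in $\alpha$. The remaining integral in $(z',\tau)$ is treated as in Lemma \ref{comp}. Since $h_0=1$ at the critical point, $A_\alpha$ is a polynomial family.

Its leading amplitude on the diagonal does not depend on $\alpha$. It therefore equals that of $A_{-1}=\Pi$.

Now multiply the amplitude in \eqref{BS} by $\lambda^{\alpha+1}$, and compose the resulting operator with $\Pi$ on both sides. This gives a polynomial family $U_\alpha$ of order $\alpha+1$. The family $N_\alpha=\Pi-A_\alpha U_\alpha$ is polynomial of order $0$, and its leading amplitude vanishes on the diagonal.

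For an operator with $N=\Pi N\Pi$, the leading amplitude modulo $q$ is determined by its restriction to the diagonal; see \cite{BG} or \cite[\S4.2]{B1}. So $N_\alpha$ is polynomial of order $-1$. The asymptotic sum $U_\alpha\sum_{k\ge0}N_\alpha^k$ is then a parametrix of $A_\alpha$. It is a polynomial family, because only finitely many $k$ contribute to each homogeneous term.

For real $\alpha\ge-1$ the elliptic Toeplitz operator $A_\alpha$ is positive definite, hence invertible. It stays invertible for nearby complex $\alpha$. Its inverse differs from the parametrix by a holomorphic family of smooth kernels. \hfill$\square$

\subsection{Proof of Proposition \ref{poly}}

Multiplication by $f$ preserves $H$. Consider
$$
T(\alpha,s)=A_\alpha^{-1}A_{\alpha+s}\,f\,\Pi .
$$
By Lemmas \ref{comp} and \ref{A}, this family is polynomial of order $-s$ in $p=(\alpha,s)$.

We first identify its trace. Fix a real $\alpha>-1$. Let $(e_k)$ be an orthonormal basis of $H$ consisting of eigenvectors of $A_\alpha$, with eigenvalues $\nu_k$. The space $H_\alpha$ is the completion of $H$ for its own norm \cite{B0,E2}. So the forms $(\Gamma(\alpha+1)\nu_k)^{-1/2}e_k$ are an orthonormal basis of $H_\alpha$. For $\re s$ large we obtain
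$$
\tr T(\alpha,s)=\sum_k\nu_k^{-1}\langle A_{\alpha+s}fe_k,e_k\rangle=Z(\alpha,s).
$$
For $\alpha=-1$ the same identity holds, with any orthonormal basis of $H$.

Next, the trace of a family \eqref{ker} of order $-s$ is the integral of its kernel over the diagonal, where $q=0$. Hence it equals
\begin{equation}\label{trace}
\sum_{j=0}^n\frac1{s-n+j}\int_Xb_j(x,x;\alpha,s)\;+\;\big(\mbox{a function holomorphic for }\re s>-1\big).
\end{equation}
Taking more terms gives the meromorphic continuation to all $s$. The pole at $s=0$ is at most simple. Its residue is $\int_Xb_n(x,x;\alpha,0)$, a polynomial in $\alpha$.

Finally, $T(\alpha,0)=f\Pi$ does not depend on $\alpha$. So the polynomial family $T(\alpha,s)-T(0,s)$ vanishes at $s=0$. By \S\ref{fam}, its normalized amplitude $b(\alpha,s)$ has flat homogeneous terms at $s=0$. Replacing $b(\alpha,s)$ by $b(\alpha,s)-b(\alpha,0)$ therefore changes only the smooth remainder. After this change both the amplitude and the remainder vanish at $s=0$, and we may divide by $s$:
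$$
T(\alpha,s)-T(0,s)=s\,T'(\alpha,s),
$$
where $T'$ is again polynomial of order $-s$.

Thus $Z(\alpha,s)-Z(0,s)=s\tr T'(\alpha,s)$ is regular at $s=0$. Its value there is the residue of $\tr T'$, which is a polynomial in $\alpha$ by \eqref{trace}. Adding the Laurent expansion of $Z(0,s)$ proves the proposition. \hfill$\square$

\bigskip\noindent{\bf Remark.} The residue calculus alone determines $Q$ only up to the constant term of $Z(0,s)$, which is not local. That constant is fixed by letting $\alpha\to\infty$ in \eqref{key}. Here the global hypothesis that $\omega$ is positive throughout $\Omega$ is used.

%%%%%%%%%%%  5  %%%%%%%%%%%%%
\section{Case of dimensions 2 and 3}

In this section $\Omega\subset\mathbb C^n$ and $\rho$ is a Fefferman defining function. Curvature forms are those of $\omega_u$, so $c_1=-(n+1)\omega_u$.

\medskip\noindent Proof of Theorem \ref{th3}: let $n=2$. The coefficient of $a_2$ is a linear combination of the Laplacian of the scalar curvature and of quadratic curvature invariants. For a K\"ahler--Einstein metric, $a_2$ is therefore a universal combination of $c_1^2$ and $c_2$.

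On a compact K\"ahler--Einstein surface with ample canonical bundle, Riemann--Roch gives $\int a_2=\int(c_1^2+c_2)/12$. A ball quotient and a product of curves have different ratios of Chern numbers, so they determine both coefficients. Hence
$$
a_0=\tfrac12\omega_u^2,\qquad a_1=\tfrac32\omega_u^2,\qquad a_2=\tfrac1{12}(c_1^2+c_2)=\omega_u^2+\tfrac1{12}\big(c_2-\tfrac13c_1^2\big).
$$
The Monge--Amp\`ere equation and the Chern--Weil formulas give
$$
\omega_u^2=\frac{2\,dV}{\pi^2u^3},\qquad c_2-\tfrac13c_1^2=\frac1{8\pi^2}|W^-|^2\,d{\rm vol}.
$$
Here $W^-$ is normed as an endomorphism of the anti-self-dual $2$-forms. By \cite{BE2}, the last form is integrable, with integral $\chi(\Omega)+\mu(X)$. Now \eqref{dim2} follows from Corollary \ref{KE}.

For the Szeg\"o kernel, apply Theorem \ref{th2} to the functions $\rho_\delta$ of \S\ref{const}. They all agree with $\rho$ near $X$, so $\sigma_0$ does not depend on $\delta$. By \eqref{approx},
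$$
\sigma_0=\lim_{\delta\to0}\int_\Omega(a_0-a_1+a_2)(\omega_\delta)=\frac1{12}\int_\Omega\big(c_2-\tfrac13c_1^2\big).
$$
By \cite{HKN}, the function $S(z,z)-\pi^{-2}\rho^{-2}$ is continuous on $\bar\Omega$. It remains to check that $\int_{\rho=\epsilon}\rho^{-2}dV/d\rho$ has no constant term. That term is the residue of $\int\rho^{s-3}dV$ at $s=0$. Near $X$ we have $a_0(\omega_\delta)=\pi^{-2}J[\rho]\rho^{-3}dV$ with $J[\rho]=1+O(\rho^3)$. So the residue is $\pi^2\ell_0$, which is zero by \eqref{nopole}.

Finally, $W^-=0$ means that the complete K\"ahler--Einstein metric has constant holomorphic sectional curvature. By uniqueness of that metric, this happens exactly when $\Omega$ is covered by the ball. \hfill$\square$

\medskip
One consequence replaces the equality in Cheng's conjecture by an inequality.

\begin{Coro}
If $\Omega\subset\mathbb C^2$ and $K(z,z)\le2\pi^{-2}u^{-3}$ everywhere, then $\Omega$ is biholomorphic to the ball.
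\end{Coro}

\noindent Proof: the integral \eqref{dim2} is nonnegative, so $K=2\pi^{-2}u^{-3}$. The Bergman metric is then Einstein, and Cheng's conjecture in dimension two \cite{NS} applies. \hfill$\square$

\bigskip\noindent{\bf Example.} The constant in \eqref{dim2} can be checked independently on the Reinhardt domain $\{|y|<1\}$, where $y=(\log|z_1|,\log|z_2|)$. Put $R=1-\epsilon$. The norms of the monomials are Bessel functions, and
$$
\int_{|y|<R}K\,dV=\sum_{k\in\mathbb Z^2}\frac{R\,I_1(2R|k|)}{I_1(2|k|)}=\frac\pi2\Big(\frac1{\epsilon^2}-\frac1{2\epsilon}-\frac12\Big)+o(1).
$$
The Monge--Amp\`ere equation reduces to an ordinary differential equation, which gives
$$
\int_{|y|<R}\omega_u^2=\frac\pi2\Big(\frac1\epsilon-\frac14-\frac{5\epsilon}{16}\Big)^2+o(1)=\frac\pi2\Big(\frac1{\epsilon^2}-\frac1{2\epsilon}-\frac9{16}\Big)+o(1).
$$
The difference tends to $\pi/32$. This agrees with $\chi=0$ and the value $\mu=3\pi/8$ of \cite{BE1}.

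\bigskip
In dimension three the Todd form again gives the exact answer.

\begin{Prop}
For $\Omega\subset\mathbb C^3$ we have $\displaystyle\fp\int_\Omega K\,dV=-\frac1{24}\,\fp\int_\Omega c_1c_2$.
\end{Prop}

\noindent Proof: let $\mathcal R$ be the curvature tensor. By Lu's formulas \cite{Lu}, for an Einstein metric $a_2$ is a combination of $\omega_u^3$ and $|\mathcal R|^2\omega_u^3$, in which the second coefficient is not zero. The form $a_3$ is a combination of these two forms and $\Delta|\mathcal R|^2\,\omega_u^3$. As above, Riemann--Roch on compact manifolds identifies the terms that are not divergences:
$$
a_3=-\tfrac1{24}c_1c_2+C\,\Delta|\mathcal R|^2\,\omega_u^3 .
$$
By Corollary \ref{KE} it suffices to show that the last term has finite part zero. Since $u/\rho=1+O(\rho^4\log\rho)$, we may compute the finite part with $u^s$. For $\re s$ large, Green's formula gives
$$
\int u^s\Delta|\mathcal R|^2\,\omega_u^3=s\int u^s|\mathcal R|^2(\Delta\log u)\,\omega_u^3+s^2\int u^s|\mathcal R|^2|\nabla\log u|^2\,\omega_u^3 .
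$$
Both integrals on the right have at most a simple pole at $s=0$. The function $\Delta\log u$ is constant, so the first integral is a combination of $\int u^sa_0$ and $\int u^sa_2$. These have no pole, by \eqref{nopole} and \eqref{approx}. Hence the right side vanishes at $s=0$. \hfill$\square$

\medskip
For $n\ge4$ Corollary \ref{KE} still computes the renormalized Bergman volume. We do not know whether $a_n$ can then be replaced by the Todd form without adding a local boundary term.

%%%%%%%%%%%  bibli  %%%%%%%%%%%%%
\end{document}
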